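\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\nul}{\operatorname{Null}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\D}{\mathcal D}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title{Index and nullity of minimal surface desingularizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_j$ be closed embedded minimal surfaces in a three-manifold which desingularize an immersed minimal surface $\Sigma$ by Scherk towers along its double curves. With no assumption of symmetry or nondegeneracy, we prove that for large $j$ the sum of the index, the nullity and the Euler characteristic of $M_j$ is at most the same sum for $\Sigma$. We also prove that the index is asymptotic to twice the genus, with bounded error when the wings converge at the rate $1/\mathrm{genus}$. It follows that $\Sph^3$ contains arbitrarily many noncongruent embedded minimal surfaces of one genus $\gamma$ and of index at most $2\gamma+10$. This disproves the finiteness assertion in a conjecture of Kapouleas and Zou.
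\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\bf General framework}
Gluing methods produce minimal surfaces of high genus in two main ways. A \emph{doubling} joins nearby copies of a surface by catenoidal bridges. A \emph{desingularization} replaces the curves along which surfaces cross by Scherk towers; see \cite{K97,K11,KW2}.

The Morse index of such surfaces has been computed only for special, highly symmetric families. Kapouleas and Wiygul \cite{KW1} showed that the Lawson surface $\xi_{\gamma,1}\subset\Sph^3$, $\gamma\ge2$, which desingularizes two great spheres, has index $2\gamma+3$ and nullity $6$. Kapouleas and Zou \cite{KZ} showed that their equator-poles doublings of large genus $\gamma$ have index $2\gamma+5$. Karpukhin and Schulz \cite{KS} treated further dihedrally symmetric surfaces, and Wiygul \cite{W} certain quotients of Karcher towers. Carlotto, Schulz and Wiygul \cite{CSW} obtained linear upper and lower bounds, with different slopes, for a symmetric free boundary desingularization.

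Without symmetry the estimates are much weaker. In $\Sph^3$, Carlotto \cite{C}, improving on Savo \cite{Sa}, proved $\ind\ge 5+2\gamma/3$ for $\gamma\ge2$. The upper bound of Ejiri and Micallef \cite{EM} has leading term $6\gamma$ when the area is bounded.

Kapouleas and Zou \cite[Section 1]{KZ} proposed a conjecture with two assertions about closed embedded minimal surfaces of genus $\gamma$ in $\Sph^3$, taken up to congruence.
\begin{enumerate}[label=(\Alph*)]
\item The least possible index is $2\gamma+3$, and only $\xi_{\gamma,1}$ attains it.
\item For each $k$, the number of such surfaces with $\ind\le 2\gamma+3+k$ has a bound which does not depend on $\gamma$.
\end{enumerate}
Thus (B) predicts that index $2\gamma+O(1)$ is exceptional.

\medskip
\paragraph{\bf Brief discussion of results}
We show that for desingularizations it is the rule. Definition \ref{Dsch} describes the sequences which we call \emph{Scherk desingularizations} of $\Sigma$. It only records the shape of the surfaces and does not refer to a construction. It involves the number $m_j$ of periods of the towers, which satisfies $2m_j=\chi(\Sigma)-\chi(M_j)$, and a bound $\eps_j\to0$ for the slope of the wings over $\Sigma$.

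\begin{theorem}[Main Theorem \ref{Tmain}]\label{TA}
Let $M_j$ be a Scherk desingularization of $\Sigma$ in a closed oriented Riemannian three-manifold. There is a constant $C$ such that for large $j$
\[
2m_j-Cm_j\eps_j\le\ind(M_j)\le\ind(M_j)+\nul(M_j)\le 2m_j+\ind(\Sigma)+\nul(\Sigma).
\]
In particular, if $M_j$ is connected of genus $\gamma_j$, then $\ind(M_j)/\gamma_j\to2$. If also $\eps_j=O(1/m_j)$, then $\ind(M_j)=2\gamma_j+O(1)$ and $\nul(M_j)=O(1)$.
\end{theorem}

The upper bound is explicit and needs no rate of convergence. For two great spheres it reads $\ind+\nul\le2\gamma+10$, and the value for $\xi_{\gamma,1}$ is $2\gamma+9$. Applying it to surfaces constructed in \cite{KW2}, we obtain the following.

\begin{theorem}[Theorem \ref{Ttori}]\label{TB}
For each $K$ there are infinitely many $\gamma$ for which $\Sph^3$ contains $K$ pairwise noncongruent closed embedded minimal surfaces of genus $\gamma$, area less than $40$, and index at most $2\gamma+10$. Hence (B) is false for every $k\ge7$.
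\end{theorem}

We do not decide (A), or (B) for $k<7$. Theorem \ref{TA} does not cover triple points or towers with more than four wings, and it does not give the exact index.

\subsection*{Outline of strategy and main ideas}
The mirror planes of a Scherk tower cut it into cells, two for each period, and the Gauss map sends each cell onto a hemisphere. As in Montiel--Ros \cite{MR}, Neumann conditions leave one negative direction on each cell. They also leave two null directions, the horizontal translations. On $M_j$ the cells are only approximate, and these $4m_j$ null directions could all become negative. Perturbing the Jacobi operator cell by cell therefore loses a multiple of $m_j$.

We avoid this loss by representing a normal variation $u$ by a vector field $V$ which is \emph{not} normal. We choose $V$ to be constant on a cell where $u$ is a translation. The principal part of the second variation, written in terms of $V$, involves only the tangent plane and the derivative of $V$. So the errors caused by replacing a cell with its model are small multiples of $\int|\nabla V|^2$, and they can be absorbed. This gives a G\aa rding inequality on a subspace of codimension $2m_j$, and a compactness argument reduces the rest to $\Sigma$. Adding tangential fields is a classical device, used for example in \cite{EM}. What is new here is the choice of $V$.

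For the lower bound we slide each cell along the double curve by its own amount. The resulting function has a corner between adjacent cells, and rounding the corner lowers the second variation. The same mechanism appears in \cite{MR,KW1,KZ}. Without an exact Jacobi field we have to estimate the error, which we do by comparison with a variation tangent to $\Sigma$.

\subsection*{Organization of the presentation}
Section \ref{S2} fixes notation. Section \ref{S3} contains the estimates on a Scherk tower, and Section \ref{S4} defines the desingularizations and transfers the estimates to them. Theorem \ref{TA} is proved in Section \ref{S5} and Theorem \ref{TB} in Section \ref{S6}.

\section{General notation and conventions}\label{S2}

\begin{notation}
$(N,g)$ is a closed oriented Riemannian three-manifold. Surfaces are oriented and may be disconnected. They have unit normal $\nu$ and shape operator $A=-\nabla\nu$. For a closed immersed minimal surface $M$ we set
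\[
Q_M(u)=\int_M|\nabla u|^2-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)u^2,
\]
where $u$ is a function on the domain of the immersion. The index and nullity of this form are $\ind(M)$ and $\nul(M)$. The letters $C,c$ denote positive constants which may change from line to line and never depend on $j$.
\end{notation}

For a vector field $V$ along $M$, let $(\nabla V)^\top$ be the endomorphism $e\mapsto(\nabla_eV)^\top$ of $TM$. With $e_1,e_2$ an orthonormal basis of $TM$, put
\[
\D(V)=|\langle\nabla V,\nu\rangle|^2+2\det(\nabla V)^\top-\sum_i\langle R(V,e_i)e_i,V\rangle .
\]

\begin{lemma}[Second variation for arbitrary fields]\label{Lsv}
Write $V=u\nu+\xi$ with $\xi$ tangent to the minimal surface $M$.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is closed and $V\in H^1$, then $Q_M(u)=\int_M\D(V)$.
\item If $M$ lies in Euclidean space and $V$ is smooth, then
\[
\D(V)=|\nabla u|^2-|A|^2u^2+\dv\Xi,\qquad \Xi=(\dv\xi)\xi-\nabla_\xi\xi+2uA\xi .
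\]
For an orthonormal basis $t,\eta$ of $TM$ we have
\begin{equation}\label{Eflux}
\langle\Xi,\eta\rangle=\langle\xi,\eta\rangle\langle\nabla_t\xi,t\rangle-\langle\xi,t\rangle\langle\nabla_t\xi,\eta\rangle+2u\langle A\xi,\eta\rangle .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For a $2\times2$ matrix, $2\det B=(\tr B)^2-\tr B^2$. So $\int\D(V)$ is the usual second derivative of area along $\exp(sV)$; see \cite[\S9]{Si}. At a closed minimal surface it depends only on the normal part of $V$. This gives (i).

For (ii) we have $\langle\nabla V,\nu\rangle=\nabla u+A\xi$ and $(\nabla V)^\top=\nabla\xi-uA$. Expand, and use $\dv A=0$ together with
\[
2\det\nabla\xi=\dv\big((\dv\xi)\xi-\nabla_\xi\xi\big)+K_M|\xi|^2,\qquad |A\xi|^2=-K_M|\xi|^2,
\]
where $K_M$ is the Gauss curvature. Writing $\dv\xi$ and $\nabla_\xi\xi$ in the basis $t,\eta$ gives \eqref{Eflux}.
\end{proof}

\section{Basic geometry}\label{S3}

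\subsection*{Scherk towers}
We use linear coordinates $(x,y,z)$ in which the Euclidean metric is
\[
dx^2+2\cos\theta\,dx\,dy+dy^2+dz^2,\qquad 0<\theta<\pi .
\]
A vector is \emph{horizontal} if it is a combination of $\partial_x$ and $\partial_y$. We put $r=\max(|x|,|y|)$ and $\nu_\alpha=\langle\partial_\alpha,\nu\rangle$ for $\alpha=x,y,z$.

By a \emph{tower} we mean a singly periodic Scherk surface $S$ with vertical period $2\ell$, whose four wings are asymptotic to half-planes parallel to those of $\{xy=0\}$, and whose horizontal planes of symmetry (\emph{mirrors}) are $z\in\ell\mathbb Z$. Its \emph{cell} is $S\cap\{0\le z\le\ell\}$. The following facts are classical; see \cite{Ka,K97}.
\begin{enumerate}[label=(\alph*)]
\item $A$ does not vanish. The Gauss map takes the cell conformally and bijectively onto one of the closed hemispheres $\{\pm\nu_z\ge0\}$, less four boundary points. It pulls the round metric back to $\frac12|A|^2$ times the induced metric.
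\item For some $R_0$, the part of $S$ in $\{r\ge R_0-1\}$ consists of four graphs over the half-planes. The derivatives of the graphing functions are $O(e^{-cr})$.
\end{enumerate}
We fix a family $\Sc$ of towers for which $\theta$, $\ell$ and the horizontal position range over a compact set. All constants in this section, including $R_0$, are uniform over $\Sc$. We write $C^R$ for the part of the cell in $\{r\le R\}$, and
\[
\mu(w)=\int_{C^R}|A|^2\,w\cdot(1,\nu_x,\nu_y)\in\R^3 .
\]

\subsection*{Estimates on a cell}

\begin{lemma}[Poincar\'e inequalities]\label{Lpoin}
There are $C$ and $R_1$ such that for $R\ge R_1$ and $w\in H^1(C^R)$
\[
\int|A|^2w^2\le\tfrac12\int|\nabla w|^2+C|\mu(w)|^2,\qquad
\int w^2\le CR^2\Big(\int|\nabla w|^2+|\mu(w)|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $n(w)=\int_{C^R}|\nabla w|^2+\int_{C^{R_0}}w^2$. Integrating along the four strips gives $\int_{s\le r\le s+1}w^2\le Cs\,n(w)$ for $s\ge R_0$. Hence
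\begin{equation}\label{Etail}
\int_{C^R}w^2\le CR^2n(w),\qquad \int_{r\ge s}|A|^2w^2\le Ce^{-cs}n(w).
\end{equation}
Since $|A|\ge c$ on $C^{R_0}$, the second inequality of the lemma follows from the first.

If the first fails, there are towers in $\Sc$, radii $R_k\to\infty$ and functions $w_k$ with $\int|A|^2w_k^2=1$, $\int|\nabla w_k|^2\le2$ and $\mu(w_k)\to0$. By \eqref{Etail} a subsequence converges locally weakly to a function $w$ on a whole cell, with $\int|A|^2w^2=1$, $\int|\nabla w|^2\le2$ and $\mu(w)=0$.

By (a), $w$ is an $H^1$ function on a hemisphere, with squared $L^2$ norm $\frac12$, orthogonal to $1,\nu_x,\nu_y$. These three functions span the Neumann eigenspaces of the eigenvalues $0$ and $2$, and the next eigenvalue is $6$. So $\int|\nabla w|^2\ge3$, a contradiction.
\end{proof}

\begin{lemma}[The second variation on a cell]\label{Lcell}
Let $R\ge R_1$, and let $V\in H^1(C^R;\R^3)$ be horizontal on the mirrors and on $\{r\ge R-1\}$. Then $w=\langle V,\nu\rangle$ satisfies
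\[
\int_{C^R}\D(V)\ge\tfrac12\int_{C^R}|\nabla w|^2-C|\mu(w)|^2-Ce^{-cR}\|V\|_{H^1(C^R)}^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $V$ is smooth. By \ref{Lsv}(ii) and \ref{Lpoin} it is enough to bound $\int\dv\Xi$.

A curve in which $S$ meets a mirror is a geodesic and a line of curvature, and its conormal $\eta$ is vertical. As $V$ is horizontal there, $\xi$ is tangent to the curve. Every term of \eqref{Eflux} then vanishes. Let $\psi=\psi(r)$ be $0$ for $r\le R-1$ and $1$ near $r=R$, with bounded derivative. It follows that
\[
\int\dv\Xi=\int\dv(\psi\Xi)=\int\psi\big(\D(V)-|\nabla w|^2+|A|^2w^2\big)+\langle\nabla\psi,\Xi\rangle .
\]

On the support of $\psi$ both $|A|$ and $|\nu_z|$ are $O(e^{-cR})$, and $V$ is horizontal. The determinant in $\D(V)$ is therefore $O(e^{-cR})|\nabla V|^2$, and $\langle\nabla V,\nu\rangle=\nabla w+O(e^{-cR})|V|$.

For the last term apply \eqref{Eflux} with $t$ tangent to the level sets of $r$. This $t$ is vertical up to $O(e^{-cR})$. Hence $\langle\xi,t\rangle=O(e^{-cR})|V|$, and
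\[
\langle\nabla_t\xi,t\rangle=\langle\nabla_tV,t\rangle+w\langle At,t\rangle=O(e^{-cR})(|\nabla V|+|V|).
\]
So the whole integrand is $O(e^{-cR})(|V|^2+|\nabla V|^2)$.
\end{proof}

\section{Desingularizations of Scherk type}\label{S4}

\subsection*{General theory}
Let $\Sigma$ be a closed immersed minimal surface in $N$. We assume that it is embedded except along a finite union $\Gamma$ of disjoint closed curves, where two sheets cross transversally.

Near each component of $\Gamma$ we fix coordinates $(x,y,z)$, with $z$ periodic, in which $\Gamma=\{x=y=0\}$ and $\Sigma=\{xy=0\}$. We require that along $\Gamma$ the coordinate $z$ is arclength and $\partial_x,\partial_y$ are unit vectors orthogonal to $\Gamma$. Along $\Gamma$ the metric then has the form used in Section \ref{S3}, with $\theta=\theta(z)$. We keep the notation $r$, $\nu_\alpha$ and the word horizontal. Outside the coordinate neighborhoods $r$ is understood to be large. The four components of $\Sigma\setminus\Gamma$ near a component of $\Gamma$ are the \emph{wings}.

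\begin{definition}[Scherk desingularizations]\label{Dsch}
Let $m_j\to\infty$ be integers and let $1/m_j\le\eps_j\to0$. A sequence of closed embedded minimal surfaces $M_j\subset N$ is a \emph{Scherk desingularization of $\Sigma$} if there are constants $\delta_0,R_0,C,c>0$, a compact family $\Sc$ of towers, and sets $Z_j\subset\Gamma$ of $2m_j$ points meeting every component of $\Gamma$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $M_j$ converges to $\Sigma$ smoothly, with multiplicity one, on compact subsets of $N\setminus\Gamma$.
\item Let $\zeta_j<\zeta_j'$ be consecutive points of $Z_j$. Then the images of $M_j$ under $(x,y,z)\mapsto m_j(x,y,z-\zeta_j)$ subconverge, smoothly on compact sets and with multiplicity one, to a tower in $\Sc$. Along the subsequence $m_j(\zeta'_j-\zeta_j)$ tends to the half-period $\ell$ of that tower.
\item In $\{R_0/m_j\le r\le\delta_0\}$, $M_j$ is the union of one graph over each wing, of the form $y=h(x,z)$ or $x=h(y,z)$, and
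\[
|Dh|\le\eps_j+Ce^{-cm_jr}.
\]
\end{enumerate}
\end{definition}

The angle and the period of the towers may vary along $\Gamma$, and $\Sigma$ may have Jacobi fields. We may enlarge $R_0$ and decrease $\delta_0$. From now on $j$ is large, and we write $M,m,\eps$ for $M_j,m_j,\eps_j$. We list the points of $Z_j$ as $z_i$, in cyclic order on each component of $\Gamma$. By (ii) and (iii), $z_{i+1}-z_i$ is comparable to $1/m$, and on the graphs
\begin{equation}\label{Ewing}
|h|\le C\eps,\qquad |\nu_z|\le C|Dh| .
\end{equation}

\begin{lemma}[Topology]\label{Lchi}
$\chi(M)=\chi(\Sigma)-2m$.
\end{lemma}

\begin{proof}
Let $T=M\cap\{r\le\delta_0\}$. By (iii), $dz$ does not vanish on the graphs, or on the tangent lines of $\partial T$. By (ii) and (a), it has exactly one zero on $T$ between consecutive planes $z=z_i$, and this zero is a nondegenerate saddle. So $\chi(T)=-2m$ by the Poincar\'e--Hopf theorem. The corresponding part of $\Sigma$ is a union of annuli, and the remaining parts of $M$ and $\Sigma$ are diffeomorphic.
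\end{proof}

\subsection*{The principal part of the second variation}
For a field $V=\sum V^\alpha\partial_\alpha$ along $M$ near $\Gamma$, put $DV=(dV^x,dV^y,dV^z)$ and
\[
\Pp(V)=\Big|\sum_\alpha\nu_\alpha\,dV^\alpha\Big|^2+2\det\Big(\sum_\alpha dV^\alpha\otimes\partial_\alpha^\top\Big).
\]
The integral of $\Pp(V)$ does not change if we scale the coordinates and the metric together, keeping the coefficients $V^\alpha$. Nor does it change if we add to $V$ a field with constant coefficients. On a tower $\Pp=\D$. On $M$ we have
\begin{equation}\label{EDP}
|\D(V)-\Pp(V)|\le C\big(|V||DV|+|V|^2\big),
\end{equation}
where $C$ does not involve the curvature of $M$.

For $R$ large the \emph{cells} of $M$ are
\[
C_i=M\cap\{r\le R/m,\ z_i\le z\le z_{i+1}\},
\]
and we set $\mu_i(w)=\int_{C_i}|A|^2w\cdot(1,\nu_x,\nu_y)$. We write $\|\cdot\|_i$ for the $H^1$ norm on $C_i$ in the metric $m^2g$. For a vector field this is the norm of its coefficients.

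\begin{lemma}[Estimates on the cells of $M$]\label{LM}
There are $C,c$, independent of $R$, such that the following hold if $R$ is large and $j$ is large in terms of $R$. Suppose that $\mu_i(w)=0$.
\begin{enumerate}[label=(\roman*)]
\item $\|w\|_i^2\le CR^2\int_{C_i}|\nabla w|^2$.
\item If $w=\langle V,\nu\rangle$ and $V$ is horizontal wherever $|\nu_z|\le\frac14$, then
\[
\int_{C_i}\Pp(V)\ge\tfrac12\int_{C_i}|\nabla w|^2-Ce^{-cR}\|V\|_i^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $R$. By \ref{Dsch}(ii), each dilated cell is the image of $C^R$, for some tower in $\Sc$, under a diffeomorphism which matches the sides. This diffeomorphism is $o(1)$-close to the identity in $C^3$, uniformly in $i$. Pull back $w$ and the coefficients $V^\alpha$. The resulting field is horizontal on the mirrors and for $r\ge R-1$. Every quadratic form in \ref{Lpoin} and \ref{Lcell} differs from its counterpart on $C_i$ by $o(1)$ times the squared $H^1$ norm. For large $j$ these errors are absorbed.
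\end{proof}

\section{Results for general desingularizations}\label{S5}

\subsection*{The upper bound}
We will choose $\delta\le\delta_0/3$ small and then $R$ large. By \ref{Dsch}(iii),
\[
\omega:=\sup\{|Dh|+r:\ (R-1)/m\le r\le3\delta\}
\]
is then as small as we wish for large $j$.

Given $u\in H^1(M)$, we construct a field $V$, depending linearly on $u$, with $\langle V,\nu\rangle=u$. It is made of three pieces.

\emph{The outer field.} Let $\sigma:\R\to[0,1]$ be smooth, equal to $0$ on $[-\frac14,\frac14]$ and to $1$ outside $[-\frac12,\frac12]$. For $r\le2\delta$ put
\[
Y=\frac{\nu_x\partial_x+\nu_y\partial_y+\sigma(\nu_z)\nu_z\partial_z}{\nu_x^2+\nu_y^2+\sigma(\nu_z)\nu_z^2}.
\]
The denominator is bounded below. Also $\langle Y,\nu\rangle=1$, and $Y$ is horizontal where $|\nu_z|\le\frac14$. Extend $Y$ to $M$ by interpolating with $\nu$ in $2\delta\le r\le3\delta$. The outer field is $uY$.

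\emph{The wing field.} For $(R-1)/m\le|s|\le2\delta$, call the points $p=(s,h,z)$ and $p'=(h,s,z)$ of two adjacent graphs \emph{partners}; here $h$ stands for the respective graphing functions. The $2\times2$ matrix whose rows are the values of $(\nu_x,\nu_y)$ at $p$ and $p'$ is within $O(\omega)$ of an antidiagonal matrix with entries $\pm\sin\theta$. So there is a unique horizontal field $V^{\rm w}$ which has the same coefficients at partner points and satisfies $\langle V^{\rm w},\nu\rangle=u$.

\emph{The core field.} On $C_i$ we can write uniquely
\begin{equation}\label{Edec}
u=c_i+\langle a_i,\nu\rangle+w_i,\qquad \mu_i(w_i)=0,
\end{equation}
where $c_i\in\R$ and $a_i$ is a horizontal field with constant coefficients. Let $a=a(z)$ be the piecewise linear horizontal field with $a(z_i)=a_i$, and put
\[
V^{\rm c}=a+(u-\langle a,\nu\rangle)Y .
\]

We let $V=V^{\rm c}$ for $r\le(R-1)/m$, $V=V^{\rm w}$ for $R/m\le r\le\delta$, and $V=uY$ for $r\ge2\delta$. In the two gaps we take convex combinations, using cutoff functions of $mr$ and of $r/\delta$ respectively. Then $V\in H^1$ and $\langle V,\nu\rangle=u$.

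\begin{prop}[A G\aa rding inequality]\label{Pgar}
The constants $\delta$ and $R$ can be fixed so that for large $j$ the following hold whenever all $2m$ numbers $c_i$ vanish.
\begin{enumerate}[label=(\roman*)]
\item For $R/m\le\rho\le\delta$ we have $\int_{r\le\rho}\Pp(V)\ge c\int_{r\le\rho}|DV|^2$.
\item $Q_M(u)\ge c\int_M|\nabla V|^2-C\int_M|V|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The wings.} For horizontal $V$ the determinant in $\Pp(V)$ is at most $|\langle\partial_x\times\partial_y,\nu\rangle|\,|DV|^2$ in absolute value. Along $\Gamma$ the vector $\partial_x\times\partial_y$ is parallel to $\partial_z$. So \eqref{Ewing} gives, on the graphs,
\begin{equation}\label{EPw}
\Pp(V)\ge|\nu_x\,dV^x+\nu_y\,dV^y|^2-C\omega|DV|^2 .
\end{equation}
For $V^{\rm w}$ the coefficients are the same functions of $(s,z)$ on both graphs of a pair. Add \eqref{EPw} at partner points, with the area elements. The two squares together dominate $c|DV|^2$, since the matrix above has bounded inverse. For small $\omega$ this proves the inequality in (i) over the region $R/m\le r\le\rho$.

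\emph{The cells.} In this paragraph $C$ does not depend on $R$. Let $E_i=\int_{C_i}|\nabla w_i|^2$. On the curves $z=z_{i+1}$ we have
\[
w_i-w_{i+1}=\langle a_{i+1}-a_i,\nu\rangle .
\]
By (a), the functions $\nu_x,\nu_y$ are uniformly independent on the part $r\le R_0/m$ of these curves. The trace inequality gives
\[
|a_{i+1}-a_i|^2\le C\big(\|w_i\|_i^2+\|w_{i+1}\|_{i+1}^2\big).
\]
On $C_i$ we have $V^{\rm c}-a_i=(a-a_i)+(w_i-\langle a-a_i,\nu\rangle)Y$, and $V^{\rm w}-a_i$ is the wing field of $w_i$. The coefficients in these formulas are bounded in $C^1(m^2g)$. Hence, by \ref{LM}(i),
\begin{equation}\label{EVa}
\|V-a_i\|_i^2\le C\big(\|w_i\|_i^2+R|a_{i+1}-a_i|^2\big)\le CR^3(E_i+E_{i+1}).
\end{equation}
The field $V-a_i$ has normal component $w_i$ and is horizontal where $|\nu_z|\le\frac14$. By \ref{LM}(ii),
\[
\int_{C_i}\Pp(V)=\int_{C_i}\Pp(V-a_i)\ge\tfrac12E_i-CR^3e^{-cR}(E_i+E_{i+1}).
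\]
Sum over $i$, and fix $R$ so large that the sum is at least $\frac14\sum E_i$. By \eqref{EVa} it then dominates a multiple of $\int_{r\le R/m}|DV|^2$. This completes the proof of (i).

\emph{The outer region.} Fix $0<\rho\le\delta$. On $\{r\ge\rho\}$ the surfaces converge smoothly. For $\rho\le r\le2\delta$ the field $V$ is horizontal, and $V(p)$ is a linear combination of $u(p)$ and $u(p')$ with smoothly converging coefficients. Up to terms $O(|u(p)|+|u(p')|)$, whose constants depend on $\rho$ and $\delta$, we have
\[
\nu_x\,dV^x+\nu_y\,dV^y=du,\qquad |DV(p)|\le C\big(|\nabla u(p)|+|\nabla u(p')|\big),
\]
and here $C$ does not depend on $\rho$ or $\delta$. By \eqref{EPw} and the smallness of $\omega$, we conclude:
\begin{equation}\label{Epos}
\parbox{0.82\textwidth}{after adding partner points, the part of the integrand $\D(V)$ which is quadratic in the first derivatives of $u$ is uniformly positive definite.}
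\end{equation}
For $r\ge2\delta$ we have $\nabla V=du\otimes Y+u\nabla Y$, and $du\otimes Y$ has rank one. So this quadratic part is exactly $|\nabla u|^2$, and \eqref{Epos} holds there too.

Now (ii) follows from \ref{Lsv}(i), from (i) and \eqref{Epos} with $\rho=\delta$, and from \eqref{EDP} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}[Upper bound]\label{Pup}
For large $j$,
\[
\ind(M)+\nul(M)\le2m+\ind(\Sigma)+\nul(\Sigma).
\]
\end{prop}

\begin{proof}
Let $\phi_1,\dots,\phi_d$ be a basis for the sum of the nonpositive eigenspaces of $Q_\Sigma$, so that $d=\ind(\Sigma)+\nul(\Sigma)$. Identify $M\cap\{r\ge R/m\}$ with the corresponding part of $\Sigma$ by graph maps. These maps are uniformly bi-Lipschitz and converge smoothly away from $\Gamma$. To compare vectors at different points, embed $N$ isometrically in a Euclidean space.

Suppose that the inequality fails for infinitely many $j$. For these $j$ there is $u_j\ne0$ with $Q_M(u_j)\le0$ which satisfies the $2m+d$ linear conditions
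\[
c_i=0\quad\text{for all }i,\qquad \int_{\Sigma\cap\{r\ge R/m\}}\langle V_j,\nu_\Sigma\rangle\phi_k=0\quad\text{for all }k .
\]
Normalize so that $\int_M|V_j|^2=1$. By \ref{Pgar}(ii), $V_j$ is bounded in $H^1(M)$.

\emph{The limit.} Let $\bar V_i$ be the average of the coefficients of $V_j$ over $C_i$. The Poincar\'e and trace inequalities on the cells give
\[
m^2\int_{C_i}|V_j-\bar V_i|^2+m\int_{C_i\cap\{r=R/m\}}|V_j-\bar V_i|^2\le C\int_{C_i}|DV_j|^2 .
\]
So the traces of $V_j$ on the four circles $r=R/m$, as functions of $z$, differ from the step function $\bar V_i$ by $O(m^{-1/2})$ in $L^2(\Gamma)$. They are bounded in $L^2(\Gamma)$, by the $H^1$ bound on the wings. Integrating along the wings, we find for $R/m\le\rho\le\delta$ that
\begin{equation}\label{Enoc}
\int_{M\cap\{r\le\rho\}}|V_j|^2\le C\rho ,
\end{equation}
and that the four traces on $r=\rho$ differ from one another by $O(\sqrt\rho)$ in $L^2(\Gamma)$.

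A subsequence converges on compact subsets of $\Sigma\setminus\Gamma$, weakly in $H^1$ and strongly in $L^2$, to a field $V_\infty$. This field is in $H^1$ on each wing, and its four traces on $\Gamma$ agree. Hence $V_\infty\in H^1(\Sigma)$. By \eqref{Enoc}, $\int_\Sigma|V_\infty|^2=1$, and $u_\infty=\langle V_\infty,\nu_\Sigma\rangle$ is orthogonal to every $\phi_k$.

\emph{Its second variation.} By \ref{Pgar}(i), \eqref{EDP} and \eqref{Enoc} we have $\int_{r\le\rho}\D(V_j)\ge-C\sqrt\rho$. Therefore $\int_{r\ge\rho}\D(V_j)\le C\sqrt\rho$. By \eqref{Epos} the last integral is lower semicontinuous under our convergence. Let $j\to\infty$ and then $\rho\to0$. Using \ref{Lsv}(i) on $\Sigma$, we obtain
\[
Q_\Sigma(u_\infty)=\int_\Sigma\D(V_\infty)\le0 .
\]
The orthogonality conditions now force $u_\infty=0$. But away from $\Gamma$ the value of $V_\infty$ at a point is a linear combination of the values of $u_\infty$ at that point and at its partner, if it has one. So $V_\infty=0$, a contradiction.
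\end{proof}

\subsection*{The lower bound}

\begin{prop}[Lower bound]\label{Plow}
For large $j$, $\ind(M)\ge2m-Cm\eps$.
\end{prop}

\begin{proof}
Take one real number $\varphi_i$ for each interval $[z_i,z_{i+1}]$, and put
\[
d_i=\varphi_i-\varphi_{i-1},\qquad P=\sum\varphi_i^2,\qquad G=\sum d_i^2 .
\]
We construct a function $u$, depending linearly on $(\varphi_i)$, such that
\begin{equation}\label{Egoal}
Q_M(u)\le-cG+C\eps^2P .
\end{equation}
This suffices. Indeed, on a cycle of $n$ points the eigenvalues of $G$ relative to $P$ are $4\sin^2(\pi k/n)$, $0\le k<n$. So the right side of \eqref{Egoal} is negative definite on a subspace of codimension at most $C(1+m\eps)\le Cm\eps$.

\emph{The test function.} Let $\kappa,t>0$ be small constants, to be chosen. Let $\lambda$ be the function which is $0$ on $(-\infty,-\kappa]$, is $1$ on $[\kappa,\infty)$, and is linear in between. Put $\lambda_i=\lambda(m(z-z_i))$. Define $\varphi(z)$ to be $\varphi_{i-1}+d_i\lambda_i$ near $z_i$, and $\varphi_i$ on the rest of $[z_i,z_{i+1}]$. Then
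\[
\int_\Gamma\varphi^2\le CP/m,\qquad \int_\Gamma|\varphi||\varphi'|\le C\sqrt{PG}.
\]
Let $r_0=\delta_0/(2m\eps)$. Then $r_0\le\delta_0/2$, $mr_0\to\infty$, and $e^{-cmr_0}\le C\eps$. Let $\psi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $f=\varphi(z)\psi(r/r_0)$.

Fix a smooth compactly supported $\beta\ge0$ on $\R^3$ which equals $1$ on $\{z=0,\ r\le R_0\}$ and vanishes for $|z|\ge\frac14\min_{\Sc}\ell$. Put $\beta_i=\beta(mx,my,m(z-z_i))$; these functions have disjoint supports. Let $s_i=\pm1$ be the sign of $\nu_z$ at the saddle of $z$ in $[z_i,z_{i+1}]$. We take
\[
u=f\nu_z+w,\qquad w=t\sum s_id_i\beta_i .
\]
Below, $C_\kappa$ may depend on $\kappa$, while $C$ does not, and $o(1)$ refers to $j\to\infty$ with $\kappa$ fixed.

\emph{The term $Q_M(f\nu_z)$.} By \ref{Lsv}(i) this equals $\int_M\D(f\partial_z)$. Since $df\otimes\partial_z$ has rank one,
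\[
\D(f\partial_z)=\nu_z^2|\nabla f|^2+F,\qquad F=f\,B(Df)+f^2B_0 .
\]
Here $Df$ is the ambient differential, and the covector map $B$ and the function $B_0$ depend smoothly on the point and the tangent plane. The field $f\partial_z$ is tangent to $\Sigma$, so \ref{Lsv}(i) on $\Sigma$ gives $\int_\Sigma F=0$.

We subtract this from $\int_MF$. On the graphs, $f$ and $Df$ take the same values as on the wings below them. By \ref{Dsch}(iii) and \eqref{Ewing} the two integrands differ by at most
\[
C(\eps+e^{-cmr})(f^2+|f||Df|)\,dr\,dz .
\]
In $\{r\le R_0/m\}$ both surfaces have area $O(m^{-2})$ over each interval $[z_i,z_{i+1}]$. As $\eps r_0\le C/m$ and $1/m\le\eps$, we obtain
\begin{equation}\label{E1}
\Big|\int_MF\Big|\le\frac{C_\kappa}m\Big(\frac Pm+\sqrt{PG}\Big)+\frac{C\eps P}m\le C_\kappa\big(\eps\sqrt{PG}+\eps^2P\big).
\end{equation}

In $\int\nu_z^2|\nabla f|^2$, the derivative of the cutoff contributes at most $C\eps^2r_0^{-1}P/m\le C\eps^2P$. The derivative of $\varphi$ contributes at most $C\kappa^{-2}\sum d_i^2I_i$. Here $I_i$ is the integral of $\nu_z^2$, in the metric $m^2g$, over the part of $M$ in $\{m|z-z_i|\le\kappa,\ r\le2r_0\}$.

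On a tower $|\nu_z|\le C|z|e^{-cr}$ near the mirror $z=0$. So for any fixed large $R'$ the region $mr\le R'$ contributes at most $C\kappa^3+o(1)$ to $I_i$. The remaining region contributes at most $C\kappa(\eps^2mr_0+e^{-cR'})$, and $\eps^2mr_0\to0$. Taking $R'$ large in terms of $\kappa$, we conclude that
\begin{equation}\label{E2}
\int_M\nu_z^2|\nabla f|^2\le(C\kappa+o(1))G+C\eps^2P .
\end{equation}

\emph{The terms containing $w$.} By \ref{Dsch}(ii) and scaling, $Q_M(w)\le Ct^2G$. On the support of $\beta_i$ we have $f=\varphi_{i-1}+d_i\lambda_i$. Thus
\[
Q_M(f\nu_z,\beta_i)=\varphi_{i-1}Q_M(\nu_z,\beta_i)+d_iQ_M(\lambda_i\nu_z,\beta_i).
\]
Polarize \ref{Lsv}(i) with the fields $\partial_z$ (cut off away from the support of $\beta_i$) and $\beta_i\nu$. The integrand is $O(m)$ on a set of area $O(m^{-2})$. So $Q_M(\nu_z,\beta_i)=O(1/m)$.

Up to $o(1)$, the number $Q_M(\lambda_i\nu_z,\beta_i)$ equals the corresponding integral on a tower $S$. Since $\nu_z$ is a Jacobi field on $S$ which vanishes at $z=0$, that integral is
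\[
\int_{S\cap\{z>0\}}\big(\langle\nabla\nu_z,\nabla\beta\rangle-|A|^2\nu_z\beta\big)+O(\kappa)=-\int_{S\cap\{z=0\}}\beta\,\partial_z\nu_z+O(\kappa).
\]
By (a), $s_i\partial_z\nu_z=|A|/\sqrt2>0$ on $S\cap\{z=0\}$. Hence there is $c_1>0$, independent of $\kappa$ and $t$, with
\begin{equation}\label{E3}
2Q_M(f\nu_z,w)+Q_M(w)\le\big(-c_1t+Ct^2+C\kappa+o(1)\big)G+C\eps\sqrt{PG}.
\end{equation}

Add \eqref{E1}, \eqref{E2} and \eqref{E3}. Choose $t$ small, then $\kappa$ small, and then $j$ large. The Cauchy--Schwarz inequality gives \eqref{Egoal}.
\end{proof}

\subsection*{Conclusion on index and nullity}

\begin{theorem}[Main Theorem]\label{Tmain}
The conclusions of Theorem \ref{TA} hold for every Scherk desingularization. In particular, for large $j$,
\[
\ind(M_j)+\nul(M_j)+\chi(M_j)\le\ind(\Sigma)+\nul(\Sigma)+\chi(\Sigma).
\]
\end{theorem}

\begin{proof}
Combine \ref{Pup}, \ref{Plow} and \ref{Lchi}. For connected $M_j$ the last of these reads $2m_j=2\gamma_j-2+\chi(\Sigma)$. The bound on the nullity is the difference of the upper and lower bounds.
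\end{proof}

\section{Results for two Clifford tori}\label{S6}

Regard $\Sph^3$ as the unit sphere of $\mathbb C^2$, with coordinates $(\zeta_1,\zeta_2)$. Let $\Sigma$ be the union of the Clifford tori
\[
\{\operatorname{Re}\zeta_1\zeta_2=0\}\quad\text{and}\quad\{\operatorname{Im}\zeta_1\zeta_2=0\}.
\]
They cross orthogonally along the two great circles $\Gamma_1=\{\zeta_2=0\}$ and $\Gamma_2=\{\zeta_1=0\}$. We use the following existence result. In the notation of \cite{KW2} it concerns the surfaces of the first type with $k=2$ and $(n_1,n_2,m)=(p,q,n)$.

\begin{theorem}[Kapouleas--Wiygul \cite{KW2}]\label{TKW}
Let $p,q$ be coprime positive integers. For every large $n$ there is a closed connected embedded minimal surface $M(p,q;n)\subset\Sph^3$ of genus $2n(p+q)+1$ with the following description.

An initial surface is formed from $\Sigma$ by inserting orthogonal Scherk towers with $2np$ periods along $\Gamma_1$ and $2nq$ periods along $\Gamma_2$. The towers are transplanted by coordinates in which $\Sigma$ is a pair of planes, and their wings are cut off, far from the core, so as to join $\Sigma$. The surface $M(p,q;n)$ is the normal graph over the initial surface of a function $v_n$, and $nv_n\to0$ in the $C^2$ norm of the metric $n^2g$.
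\end{theorem}

For fixed $p,q$ the initial surfaces satisfy conditions (i)--(iii) of \ref{Dsch}, with $m=2n(p+q)$. Passing to the graph changes the slopes by $o(1)$, and elliptic regularity upgrades $C^2$ convergence to smooth convergence. So $M(p,q;n)$, as $n\to\infty$, is a Scherk desingularization of $\Sigma$.

\begin{theorem}\label{Ttori}
For fixed coprime $p,q$ and large $n$, the surface $M(p,q;n)$, of genus $\gamma$, has area less than $40$ and index at most $2\gamma+10$. Consequently Theorem \ref{TB} holds.
\end{theorem}

\begin{proof}
The Jacobi operator of a Clifford torus is $\Delta+4$, and the eigenvalues of $-\Delta$ are $2(a^2+b^2)$ for $(a,b)\in\mathbb Z^2$. So each torus has index $5$ and nullity $4$. Since $\chi(\Sigma)=0$, Theorem \ref{Tmain} gives
\[
\ind+\nul\le(2\gamma-2)+18 .
\]
The nullity is at least $6$. Indeed, a Killing field of $\Sph^3$ tangent to a surface of genus $\gamma\ge2$ vanishes on it, and is therefore zero. Hence $\ind\le2\gamma+10$. The areas converge to $4\pi^2<40$.

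Given $K$, choose a prime $L\ge2K+1$. There are at least $K$ pairs $p<q$ with $p+q=L$, and all of them are coprime. For every large $n$ the corresponding surfaces $M(p,q;n)$ all exist, have the same genus $2nL+1$, and satisfy the bounds just proved.

It remains to distinguish them. In $\{r\ge R/n\}$, interior estimates for minimal graphs of bounded slope give $|A|\le C+Cn/R$. In $\{r\le R/n\}$ the dilated surfaces converge smoothly to orthogonal towers. The maximum of $|A|$ on such a tower is inversely proportional to its period, and the shorter of the two periods is $\pi/(nq)$. Taking $R$ large, we find
\[
\lim_{n\to\infty}\frac1n\max_{M(p,q;n)}|A|=c_*q
\]
for an absolute constant $c_*>0$. So for large $n$ surfaces with different values of $q$ are not congruent.
\end{proof}

\end{document}
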